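\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=28mm]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\aL}{\mathfrak{a}}
\newcommand{\gL}{\mathfrak{g}}
\newcommand{\nL}{\mathfrak{n}}
\newcommand{\uL}{\mathfrak{u}}
\newcommand{\OO}{{\cal O}}
\newcommand{\LL}{{\cal L}}
\newcommand{\Cc}{{\cal C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\amin}{\alpha_{\min}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\prf}{\noindent{\sl Proof.\ }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newcommand{\mainthm}[2]{\medskip\noindent{\bf Theorem #1}\quad{\sl #2}\medskip}

\newtheorem{df}{\sc Definition}[section]
\newtheorem{thr}[df]{\bf Theorem}
\newtheorem{lem}[df]{\sc Lemma}
\newtheorem{prp}[df]{\sc Proposition}

\begin{document}

\title{{\sc Prescribing the growth indicator of a discrete subgroup of a semisimple Lie group}}
\author{Claude}
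\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a semisimple real Lie group without compact factors. By a theorem of Quint, the growth indicator of a Zariski dense discrete subgroup of $G$ is homogeneous, concave, upper semicontinuous, invariant under the opposition involution, and positive in the interior of its support. We ask whether this list of properties is complete. We show that every such function is, up to a scalar factor, a growth indicator if and only if $G$ is simple and either has real rank at most two or has restricted root system $F_4$. For arbitrary $G$ we determine, again up to a scalar factor, the growth indicators of all Zariski dense transverse subgroups: the only further condition is a bound by an explicit piecewise linear function. In $\SL_3(\RR)$ every function with Quint's properties which is at most $\rho/2$ occurs.
\end{abstract}

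\section{Introduction}

Let $G\ne\{1\}$ be the identity component of the group of real points of a connected semisimple linear algebraic group over $\RR$, and assume that $G$ has no compact factors. We fix a Cartan decomposition $G=K\exp(\aL^+)K$ and write $\kappa:G\to\aL^+$ for the Cartan projection, $\Sigma^+$ and $\Pi$ for the positive and the simple restricted roots, $\rho$ for the half sum of the positive roots counted with multiplicity, and $\iota$ for the opposition involution. The boundary $\partial\aL^+$ of the Weyl chamber is the union of its {\sf walls}.

The orbit of a discrete subgroup $\Gamma\subset G$ may grow at different exponential rates in different directions of $\aL^+$. These rates are recorded by the {\sf growth indicator} $\psi_\Gamma$ of J.-F.~Quint (\cite{Q1}), which replaces the critical exponent in higher rank. Its support is the {\sf limit cone} of Y.~Benoist (\cite{Be}). For products of two Hadamard spaces the same function was studied by G.~Link (\cite{L1}, \cite{L2}) as the exponent of growth of a given slope. If $\Gamma$ is Zariski dense, Benoist showed that the limit cone is convex, $\iota$-invariant and has non-empty interior. He also proved the converse: every closed cone in $\aL^+$ with these properties is such a limit cone. Quint showed that $\psi_\Gamma$ is concave. To our knowledge the corresponding converse question, which concave functions are growth indicators, has not been answered. It is the subject of this paper.

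In the classes of groups where $\psi_\Gamma$ is well understood it is a rather special function. For lattices it equals $2\rho$. For Schottky groups and, more generally, for Borel Anosov groups it is analytic and strictly concave on non-collinear directions in the interior of the limit cone (\cite{Q2}, \cite{Sa}, \cite{PS}). Strict concavity was recently extended to relatively Anosov groups by D.~M.~Kim, H.~Oh and A.~Zimmer (\cite{KOZ}); see also the work of E.~Reyes and T.~Wang (\cite{RW}). These Anosov and relatively Anosov groups belong to the larger class of transverse groups, to which much of Patterson--Sullivan theory has been extended (\cite{CZZ}).

We now give the definitions needed for our statements. We use the norm on $\aL$ induced by the Killing form.

\begin{df}\label{defpsi}
For an open cone $\Cc\subset\aL$ let $\delta_{\Cc}\in\RR\cup\{-\infty\}$ be the abscissa of convergence of the series $\sum e^{-s\|\kappa(\gamma)\|}$, taken over all $\gamma\in\Gamma$ with $\kappa(\gamma)\in\Cc$. The {\sf growth indicator} of $\Gamma$ is given by $\psi_\Gamma(0)=0$ and
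$$\psi_\Gamma(v):=\|v\|\cdot\inf_{\Cc\ni v}\delta_{\Cc}\,,\qquad v\in\aL^+\setminus\{0\}\,.$$
\end{df}

\begin{df}\label{defadm}
A function $\psi:\aL^+\to[0,\infty)\cup\{-\infty\}$ with $\psi(0)=0$ is {\sf admissible} if it is positively homogeneous, concave, upper semicontinuous and $\iota$-invariant, the closed convex cone $\LL_\psi:=\{\psi\ge0\}$ has non-empty interior, and $\psi>0$ on this interior.
\end{df}

The theorems of Benoist and Quint say that $\psi_\Gamma$ is admissible whenever $\Gamma$ is discrete and Zariski dense. Since always $\psi_\Gamma\le2\rho$, a converse can only hold up to scaling. Our first result decides for which groups it does.

\mainthm{A}{The following are equivalent.
\begin{enumerate}
\item[{\rm (i)}] Every admissible function has a positive multiple which is the growth indicator of a Zariski dense discrete subgroup of $G$.
\item[{\rm (ii)}] The Lie algebra of $G$ is simple, and its real rank is at most two or its restricted root system has type $F_4$.
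\end{enumerate}
If {\rm (ii)} holds, then all sufficiently small positive multiples occur.}

Both implications come from one piecewise linear function on $\aL^+$. Let $P$ be the minimal parabolic subgroup associated with $\aL^+$ and $\OO=Pw_0P$ the open Bruhat cell. An {\sf ideal} is a set $I\subseteq\Sigma^+$ with $(I+\Sigma^+)\cap\Sigma^+\subseteq I$. It determines the unipotent group $U_I:=\exp\uL_I$, where $\uL_I:=\bigoplus_{\beta\in I}\gL_{-\beta}$.

\begin{df}\label{defm}
An ideal $I$ is {\sf large} if $U_I\cap\OO\ne\emptyset$. For $v\in\aL^+$ we put
$$m(v):=\max_{I\ \mathrm{large}}\ \min_{\beta\in I}\ \beta(v)\,.$$
\end{df}

For $G=\SL_n(\RR)$ and $v=(v_1\ge\dots\ge v_n)$ we will see that $m(v)=\min_i\,(v_i-v_{i+\lceil n/2\rceil})$. In particular $m=\rho$ for $\SL_3(\RR)$.

Put $\amin:=\min_{\alpha\in\Pi}\alpha$. A subgroup $\Gamma$ is {\sf regular} if for every $R$ only finitely many $\gamma\in\Gamma$ satisfy $\amin(\kappa(\gamma))\le R$. It is {\sf transverse} if in addition any two distinct points of its limit set in $G/P$ are opposite. It is {\sf Borel Anosov} if it is finitely generated and $\amin(\kappa(\gamma))$ grows at least linearly with the word length of $\gamma$ (see \cite{KLP}, \cite{BPS} for the equivalence with the usual definition).

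\mainthm{B}{There exists $c=c(G)>0$ such that every admissible function $\psi\le c\cdot m$ is the growth indicator of a Zariski dense, free, transverse subgroup of $G$. This subgroup is an increasing union of Zariski dense Borel Anosov groups whose growth indicators converge to $\psi$ on the interior of $\LL_\psi$. For $G=\SL_n(\RR)$ one can take $c=1/2$.}

Notice that $\psi$ is allowed to be positive on a wall wherever $m$ is. The next result shows that $m$ cannot be replaced by a function of larger order.

\mainthm{C}{Let $\Gamma\subset G$ be discrete. If $\Gamma$ is regular, or if $\psi_\Gamma\le0$ on $\partial\aL^+$, then $\psi_\Gamma\le\dim(G/P)\cdot m$.}

Together these two theorems give a classification which is valid for every $G$.

\mainthm{D}{An admissible function $\psi$ has a positive multiple which is the growth indicator of a Zariski dense transverse subgroup if and only if $\psi\le C\cdot m$ for some $C>0$. The same holds with ``regular'' in place of ``transverse'' and, if $\psi\le0$ on $\partial\aL^+$, with ``discrete'' in place of ``transverse''.}

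In particular, the regularity known for relatively Anosov groups does not extend to transverse groups.

\mainthm{E}{If $G$ has real rank at least two, then it contains a Zariski dense transverse subgroup whose growth indicator is linear on the limit cone, and one whose growth indicator is non-differentiable at a dense set of interior points of the limit cone. If the rank is at least three, it also contains one whose growth indicator is discontinuous as a function on the limit cone.}

We use a convergence criterion which appears in \cite{L2}. There the orbit is sorted by slope, and the Poincar\'e series is weighted by a homogeneous, in general non-linear, function of the distance vector. Comparing this weight with the exponent of growth decides which slopes contribute (\cite[Proposition 4.1 and Section 6]{L2}). We run this comparison in the opposite direction: we take $\psi$ itself as the weight and build a group, one slope at a time, for which the weighted series only just converges. The proof of Theorem C resembles that of \cite[Theorem 7.3]{L2} in that it counts overlapping shadows of orbit points of one slope. The new ingredient is the role of large ideals. Exponentially many generators of a given slope can be placed in ping-pong position along a self-affine Cantor set in $U_I$, and this requires only the roots in $I$ to be large on that slope.

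Several other ideas are borrowed. Schottky groups of infinite rank and estimates for the Cartan projection of generic products go back to \cite{Be}. That the exponent of a free product can be dictated by a factor with convergent Poincar\'e series was used by F.~Dal'bo, J.-P.~Otal and M.~Peign\'e (\cite{DOP}). The closest realization theorem we know concerns a single number: R.~Coulon, M.~Louvaris, D.~T.~Wise and G.~Yehuda (\cite{CLWY}) show that there is no gap in the lower half of the growth spectrum of a hyperbolic group, and the factor $1/2$ in Theorem B is analogous to theirs. A.~Skenderi (\cite{Sk}) approximates critical exponents in higher rank by those of free semigroups. Upper bounds for $\psi_\Gamma$ of a different kind appear in \cite{KMO} and \cite{Wo}, and the intersection of conjugacy classes with Bruhat cells is studied in \cite{EG}.

Three questions are left open. We do not determine the best constant in Theorem B. The groups which realize $\psi$ exactly have infinite rank, and for finitely generated groups we only obtain approximations. Finally, for the groups $G$ excluded in Theorem A we do not describe the growth indicators of non-regular subgroups which are positive somewhere on a wall.

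Section~\ref{Prelim} collects standard facts and the convergence criterion for weighted series. In Section~\ref{Ideals} we study the function $m$ and find the groups for which it vanishes only at the origin. Theorem C is proved in Section~\ref{Obstruction}. Section~\ref{Branch} provides the Cantor sets and a product estimate, which are used in Section~\ref{Construction} to prove Theorem B. In Section~\ref{Consequences} we deduce Theorems A, D and E.

\section{Preliminaries}\label{Prelim}

In this section we fix notation and recall the structure theory we need. General references are \cite{Kn} and \cite{BQ}.

Let $\Theta$ be the Cartan involution. Together with the Killing form it defines a scalar product on $\gL$ for which the root spaces are orthogonal. We write $A=\exp\aL$ and $P=MAN$, where $M$ is the centralizer of $A$ in $K$, and $N^-=\exp\nL^-$ with $\nL^-=\bigoplus_{\beta\in\Sigma^+}\gL_{-\beta}$. We fix a representative $w_0\in K$ of the longest element of the Weyl group $W$, so that $\iota=-\Ad(w_0^{\pm1})$ on $\aL$. For $u\in\aL^+$, $\zeta\in\nL^-$ and $g,g_1,g_2\in G$ we have
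\begin{eqnarray}
\|\Ad(\exp u)\zeta\|&\le& e^{-\amin(u)}\|\zeta\|\,,\label{contract}\\
\|\kappa(g_1gg_2)-\kappa(g)\|&\le&\|\kappa(g_1)\|+\|\kappa(g_2)\|\,.\label{lipschitz}
\end{eqnarray}

The cell $\OO$ is open and dense in $G$ and stable under inversion. Two flags $gP,g'P\in G/P$ are {\sf opposite} if $g^{-1}g'\in\OO$. The set $w_0^{\pm1}\OO=N^-MAN$ is diffeomorphic to $N^-\times M\times A\times N$ via the product map. As both $\OO$ and $N^-P$ are open and dense, $N^-$ meets $\OO$.

We will use the automorphism $\sigma$ of $G$ given by $\sigma(g):=w_0\Theta(g)w_0^{-1}$. It preserves $P$, $N^-$ and $\OO$, and $\sigma(\exp u)=\exp(\iota u)$ for $u\in\aL$.

Let $g_n=k_n\exp(\kappa(g_n))\,l_n$ with $k_n,l_n\in K$, and suppose that $k_n\to k$, $l_n\to l$ and $\amin(\kappa(g_n))\to\infty$. Then (\ref{contract}) gives
\begin{equation}\label{dynamics}
g_n\eta\to kP\qquad\mbox{for all $\eta$ in the open dense set }\ l^{-1}N^-P/P\,.
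\end{equation}
The {\sf limit set} of a regular subgroup consists of the flags $kP$ obtained in this way from sequences of distinct elements.

By a theorem of J.~Tits (\cite{Ti}) there are representations $\pi_\alpha$ of $G$ on Euclidean spaces, unit vectors $e_\alpha$ and a basis $(\chi_\alpha)_{\alpha\in\Pi}$ of $\aL^*$ with the following properties. For $g\in G$ we have $\log\|\pi_\alpha(g)\|=\chi_\alpha(\kappa(g))$. The vector $e_\alpha$ is fixed by $N$, fixed up to sign by $M$, and multiplied by $e^{\chi_\alpha(u)}$ under $\exp u\in A$. Finally $\pi_\alpha(N^-)e_\alpha\subset e_\alpha+e_\alpha^\perp$. Consequently
\begin{eqnarray}
\chi_\alpha(\kappa(gg'))&\le&\chi_\alpha(\kappa(g))+\chi_\alpha(\kappa(g'))\qquad\mbox{for }g,g'\in G\,,\label{subadd}\\
\chi_\alpha(\kappa(g))&\ge&\chi_\alpha(u)\qquad\mbox{for }u\in\aL,\ g\in N^-M\exp(u)N\,.\label{lowerk}
\end{eqnarray}

It is immediate from Definition~\ref{defpsi} that $\psi_\Gamma$ is upper semicontinuous and increases with $\Gamma$. The only deeper fact we use is the following.

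\begin{thr}[\cite{Be}, \cite{Q1}]\label{quint}
If $\Gamma\subset G$ is discrete and Zariski dense, then $\psi_\Gamma$ is admissible.
\end{thr}

An admissible function, extended by $-\infty$ outside $\aL^+$, is superadditive, continuous on the interior of $\LL_\psi$, and bounded above by a multiple of the norm. The next statement is the form of \cite[Proposition 4.1]{L2} that we need; see also \cite{Q1}.

\begin{prp}\label{criterion}
Let $\Gamma\subset G$ be discrete.
\begin{enumerate}
\item[{\rm (a)}] If $f:\aL^+\to\RR\cup\{-\infty\}$ is homogeneous and upper semicontinuous with $f(0)=0$, and $\sum_{\gamma\in\Gamma}e^{-f(\kappa(\gamma))}<\infty$, then $\psi_\Gamma\le f$.
\item[{\rm (b)}] Let $\Cc\subseteq\aL^+$ be a closed cone and $s\in\RR$ such that $\psi_\Gamma<s$ on the unit vectors of $\Cc$. Then for some $\eps>0$ the series $\sum e^{-s\|\kappa(\gamma)\|}$, taken over all $\gamma$ with $\mathrm{dist}(\kappa(\gamma),\Cc)\le\eps\|\kappa(\gamma)\|$, converges.
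\end{enumerate}
\end{prp}
\prf (a) Let $v$ be a unit vector and $s>f(v)$. Then $f\le s\|\cdot\|$ on an open cone $\Cc$ containing $v$, so $\delta_\Cc\le s$ and $\psi_\Gamma(v)\le s$.

(b) By compactness the unit vectors of $\Cc$ are covered by finitely many open cones $\Cc'$ with $\delta_{\Cc'}<s$. Their union contains a neighborhood of this set of unit vectors.\qed

\section{Large ideals}\label{Ideals}

Here we determine where $m$ vanishes, and we compute $m$ for the special linear group.

The ideal $\Sigma^+$ is large, the empty ideal is not, and an ideal containing a large one is large. Hence $m$ is a homogeneous Lipschitz function with $m\ge\amin$. For $\alpha\in\Pi$ let $\varpi_\alpha\in\aL^+$ be the vector on which $\alpha$ takes the value $1$ and the other simple roots vanish, and put $I_\alpha:=\{\beta\in\Sigma^+:\beta(\varpi_\alpha)>0\}$. If $I_\alpha$ is large, then $m\ge\alpha$. Otherwise $I_\alpha$ contains no large ideal, so $m(\varpi_\alpha)=0$. Therefore
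\begin{equation}\label{mpositive}
m>0\ \mbox{ on }\ \aL^+\setminus\{0\}\quad\Longleftrightarrow\quad I_\alpha\ \mbox{is large for every }\alpha\in\Pi\,.
\end{equation}
The condition on the right only depends on the Weyl group. To see this, let $w_\alpha$ be the longest element of the subgroup of $W$ generated by the simple reflections other than the one in $\alpha$.

\begin{lem}\label{word}
Let $t_1\cdots t_\ell$ be a reduced word for $x:=w_0w_\alpha$. Then $I_\alpha$ is large if and only if the word $t_\ell\cdots t_1t_1\cdots t_\ell$ contains a reduced word for $w_0$ as a subword.
\end{lem}
\prf A positive root $\beta$ satisfies $x\beta<0$ exactly when $\beta\in I_\alpha$. Hence $N^-\cap x^{-1}Nx=U_{I_\alpha}$ and $x^{-1}Nx=(N\cap x^{-1}Nx)\,U_{I_\alpha}$, which gives
$$PU_{I_\alpha}P=(Px^{-1}P)(PxP)=(Pt_\ell P)\cdots(Pt_1P)(Pt_1P)\cdots(Pt_\ell P)\,.$$
By the multiplication rule for Bruhat cells, the right-hand side is a union of cells $PwP$, where each $w$ is the product of a subword, and hence of a reduced subword. This proves necessity. Conversely, $P$ lies in the closure of each $Pt_iP$. So if there is a reduced subword for $w_0$, the closure of $PU_{I_\alpha}P$ contains $\OO$. Since $\OO$ is open, it meets $PU_{I_\alpha}P$, and therefore it meets $U_{I_\alpha}$.\qed

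\begin{prp}\label{types}
The function $m$ is positive on $\aL^+\setminus\{0\}$ if and only if $W$ is irreducible and has rank at most two or type $F_4$.
\end{prp}
\prf We use (\ref{mpositive}), Lemma~\ref{word} and the tables in \cite{Bo}. If $W$ is reducible, the word in Lemma~\ref{word} involves only one factor, so no $I_\alpha$ is large.

In rank one we have $x=w_0$. If $W$ is dihedral of order $2q$ with $q\ge3$, then $x$ is an alternating word of length $q-1$. The doubled word contains an alternating subword of length $2q-3\ge q$, hence a reduced word for $w_0$.

The two middle letters of the doubled word coincide, so $I_\alpha$ can only be large if $w_0$ has length at most $2\ell-1$. For a suitable end node $\alpha$ of the diagram the lengths are as follows:
$$\begin{array}{l|ccccc}
 & A_n\ (n\ge3) & D_n\ (n\ge4) & E_6 & E_7 & E_8\\ \hline
\ell & n & 2n-2 & 16 & 27 & 57\\
\mbox{length of }w_0 & n(n+1)/2 & n(n-1) & 36 & 63 & 120
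\end{array}$$
In each case the length of $w_0$ exceeds $2\ell-1$. If $W$ has type $B_n$, with simple reflections $s_1,\dots,s_n$ and $s_n$ a sign change, then for the first node we get $x=s_1\cdots s_{n-1}s_ns_{n-1}\cdots s_1$. The doubled word contains $s_n$ twice, whereas every reduced word for $w_0$ contains it $n$ times. This excludes $n\ge3$.

There remains the type $F_4$. By Lemma~\ref{word} we may assume that $G$ is split. By the symmetry of the Coxeter diagram it suffices to treat the two long simple roots. In the coordinates of \cite{Bo} the corresponding vectors $\varpi_\alpha$ are positive multiples of $\epsilon_1+\epsilon_2$ and $2\epsilon_1+\epsilon_2+\epsilon_3$. The four roots
$$\epsilon_1+\epsilon_3\,,\quad \epsilon_1-\epsilon_3\,,\quad \epsilon_2+\epsilon_4\,,\quad \epsilon_2-\epsilon_4$$
are positive on both vectors, so they lie in $I_\alpha$. They are long and mutually orthogonal. Hence the four associated copies of $\SL_2(\RR)$ commute, and the product of the four reflections is $-1=w_0$. In each copy a non-trivial lower unipotent element has the form $bwb'$, where $b,b'$ lie in that copy and in $P$, and $w$ represents the reflection. The product of four such elements belongs to $U_{I_\alpha}\cap Pw_0P$.\qed

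For $G=\SL_n(\RR)$ let $P$ be the group of upper triangular matrices. Then $\OO$ consists of the matrices all of whose lower left corner minors are non-zero. We put $l:=\lfloor n/2\rfloor$ and $l':=\lceil n/2\rceil$, and we let $\uL$ be the space of matrices $Z$ with $Z_{ij}=0$ unless $i-j\ge l'$. It has the form $\uL_I$ for an ideal $I$, and $ZZ'=0$ for all $Z,Z'\in\uL$.

\begin{lem}\label{sln}
The set $\uL^*:=\{Z\in\uL:1+Z\in\OO\}$ is non-empty, open in $\uL$ and stable under multiplication by non-zero scalars. Moreover $m(v)=\min_{1\le i\le l}\,(v_i-v_{i+l'})$.
\end{lem}
\prf An element $Z\in\uL$ is determined by its lower left $l\times l$ block $B$, which is an arbitrary lower triangular matrix. For $k\le l$ the corner minor of $1+Z$ of size $k$ is that of $B$. For $l<k<n$ it equals, up to sign, the corner minor of size $n-k\le l$ of $(1+Z)^{-1}=1-Z$, by Jacobi's identity. So $Z\in\uL^*$ if and only if all lower left corner minors of $B$ are non-zero. Such lower triangular $B$ exist because $N^-$ meets $\OO$ in $\SL_l(\RR)$. This proves the first claim and the inequality $m(v)\ge\min_i(v_i-v_{i+l'})$.

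Now let $I$ be an ideal with $\min_{\beta\in I}\beta(v)>v_i-v_{i+l'}$ for some $i$, and let $y\in U_I=1+\uL_I$. The first $i+l'$ rows of $y-1$ have non-zero entries only in the first $i-1$ columns. Hence $y-1$ has rank at most $(i-1)+(n-i-l')=l-1$. The corner minor of $y$ of size $l$ equals that of $y-1$, so it vanishes, and $I$ is not large.\qed

\section{An obstruction at the walls}\label{Obstruction}

The aim of this section is Theorem C. The idea is that too many orbit points of one slope must have shadows which overlap modulo $U_I$, and that such overlaps produce elements close to a wall if $I$ is not large.

\begin{lem}\label{nearwall}
If the ideal $I$ is not large, then $\amin\circ\kappa$ is bounded on $U_I$.
\end{lem}
\prf Suppose that $u_n\in U_I$ and $\amin(\kappa(u_n))\to\infty$. By (\ref{dynamics}), after passing to a subsequence there is a flag $\xi$ such that $u_n\eta\to\xi$ for all $\eta$ in an open dense subset of $G/P$. We can choose $\eta$ in this subset, opposite to $\xi$, and of the form $\eta=xP$ with $x\in N^-$. For large $n$ the flags $xP$ and $u_nxP$ are then opposite, that is $x^{-1}u_nx\in\OO$. But $U_I$ is normal in $N^-$, so $I$ is large.\qed

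\begin{thr}\label{linearbound}
Let $\Gamma\subset G$ be discrete, and assume that $\Gamma$ is regular or that $\psi_\Gamma\le0$ on $\partial\aL^+$. Then for every ideal $I$ which is not large
$$\psi_\Gamma\ \le\ \lambda_I:=\sum_{\beta\in\Sigma^+\setminus I}\dim\gL_\beta\cdot\beta\,.$$
\end{thr}
\prf For $u\in\aL^+$ put $\Gamma(u):=\{\gamma\in\Gamma:\|\kappa(\gamma)-u\|\le1\}$. The constants and compact sets below do not depend on $u$.

Let $N_1\subset N^-$ be the exponential of the closed unit ball of $\nL^-$, and $P_1$ a compact neighborhood of the identity in $P$. Finitely many sets $k_iN_1P_1$ cover $K$, and the sets $\exp(-u)P_1\exp(u)$, $u\in\aL^+$, lie in one compact set. So by the Cartan decomposition there is a compact set $B_1\subset G$ with
$$\Gamma(u)\subseteq\bigcup_i k_iN_1\exp(u)B_1\,.$$
Let $Q$ and $Q_u$ be the images of $N_1$ and $\exp(u)N_1\exp(-u)$ in the group $N^-/U_I$. Then $Q_u\subseteq Q$, and the Haar measure of $Q_u$ is $e^{-\lambda_I(u)}$ times that of $Q$. We choose a maximal family of disjoint translates $x_jQ_u$ with $x_j\in N_1$. They are contained in $Q^2$, so there are at most $Ce^{\lambda_I(u)}$ of them. By maximality, and since $U_I$ is normalized by $N^-$ and by $A$,
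$$N_1\exp(u)\subseteq\bigcup_j x_j\exp(u)\,U_IN_1^2\,.$$
Thus $\Gamma(u)$ is covered by at most $C'e^{\lambda_I(u)}$ left translates of $U_IB_2$, where $B_2:=N_1^2B_1$.

If $\gamma,\gamma'\in\Gamma(u)$ lie in the same translate, then $\gamma^{-1}\gamma'\in B_2^{-1}U_IB_2$. By Lemma~\ref{nearwall} and (\ref{lipschitz}) we have $\amin(\kappa(\gamma^{-1}\gamma'))\le R$ for a constant $R$. Fixing $\gamma$ and varying $\gamma'$ we obtain
$$\#\Gamma(u)\le C'e^{\lambda_I(u)}\,\nu(2\|u\|+2)\,,$$
where $\nu(T)$ is the number of $\gamma\in\Gamma$ with $\amin(\kappa(\gamma))\le R$ and $\|\kappa(\gamma)\|\le T$.

If $\Gamma$ is regular, then $\nu$ is bounded. If $\psi_\Gamma\le0$ on $\partial\aL^+$, then $\nu$ grows subexponentially by Proposition~\ref{criterion} (b), because the Cartan projections counted by $\nu$ stay at bounded distance from $\partial\aL^+$. Summing over a maximal $1$-separated subset of $\aL^+$, we see in both cases that
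$$\sum_{\gamma\in\Gamma}e^{-\lambda_I(\kappa(\gamma))-\eps\|\kappa(\gamma)\|}<\infty\qquad\mbox{for all }\eps>0\,.$$
The claim follows from Proposition~\ref{criterion} (a).\qed

Given $v\in\aL^+$, the ideal $I=\{\beta\in\Sigma^+:\beta(v)>m(v)\}$ is not large by the definition of $m$, and $\lambda_I(v)\le\dim(G/P)\cdot m(v)$. This proves Theorem C.

\section{Branchings of given slope}\label{Branch}

We now prepare the proof of Theorem B. First we construct self-affine Cantor sets of pairwise opposite flags whose scaling has a prescribed slope.

Let $v$ be an interior point of $\aL^+$, $L>0$, $a:=\exp(Lv)$, and $D\subset N^-$ a finite set with at least two elements. For a word $p=(d_0,\dots,d_{k-1})\in D^k$, $k\ge0$, we put
$$n_p:=d_0\,(ad_1a^{-1})\cdots(a^{k-1}d_{k-1}a^{1-k})\in N^-\,,$$
and we let $E(D)$ be the closure of the set of all $n_p$. The distance from $1$ to $\exp\zeta_1\cdots\exp\zeta_k$ in the left invariant metric of $N^-$ is at most $\sum\|\zeta_i\|$, so $E(D)$ is compact by (\ref{contract}). Hence so is
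$$Y(D):=\big\{(aea^{-1})^{-1}d^{-1}d'\,(ae'a^{-1})\ :\ d,d'\in D,\ d\ne d',\ e,e'\in E(D)\big\}\,.$$

\begin{df}
The pair $(L,D)$ is a {\sf branching} of slope $v$ if $Y(D)\subset\OO$. Its {\sf rate} is $(\log\#D)/L$. We denote by $b(v)$ the supremum of the rates of all branchings of slope $v$.
\end{df}

If $p\ne p'$ are words of the same length whose longest common prefix has length $c$, then by definition
\begin{equation}\label{turn}
n_p^{-1}n_{p'}\in a^c\,Y(D)\,a^{-c}\,.
\end{equation}
Replacing $D$ by $a^rDa^{-r}$ conjugates $E(D)$ and $Y(D)$ by $a^r$. So without changing the rate of a branching we can move $E(D)$ into any given neighborhood of the identity.

\begin{prp}\label{rates}
There exists $c_1=c_1(G)>0$ such that $b\ge c_1m$ in the interior of $\aL^+$. For $G=\SL_n(\RR)$ we have $b\ge m$.
\end{prp}
\prf For each of the finitely many large ideals $I$ we fix $y_I\in U_I\cap\OO$. There is $\eps>0$ such that $g^{-1}y_I^{\pm1}g'\in\OO$ for all $I$ and all $g,g'\in N^-$ at distance at most $\eps$ from $1$. We choose $L_0$ with $\|\log y_I\|\sum_{i\ge1}e^{-iL_0}\le\eps$ for all $I$.

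Given $v$, let $I$ be a large ideal with $\min_{\beta\in I}\beta(v)=m(v)$, and put $D:=\{1,y_I\}$, $L:=L_0/m(v)$. On $\uL_I$ the map $\Ad(a)$ has norm at most $e^{-L_0}$. Hence $aE(D)a^{-1}$ lies within distance $\eps$ of $1$, and $(L,D)$ is a branching of rate $m(v)\log2/L_0$.

For $\SL_n(\RR)$ we use Lemma~\ref{sln}. Fix $Z_0\in\uL^*$, and $C\ge1$ such that $\uL^*$ contains the closed ball in $\uL$ of radius $4e^{-C}\|Z_0\|$ about $Z_0$. For $q\ge2$ put
$$D:=\{1+tZ_0:t=0,1,\dots,q-1\}\,,\qquad L:=(\log q+C)/m(v)\,.$$
On $\uL$ the map $\Ad(a)$ has norm at most $e^{-C}/q$. So every element of $aE(D)a^{-1}$ has the form $1+Z$ with $Z\in\uL$ and $\|Z\|\le2e^{-C}\|Z_0\|$. Every element of $Y(D)$ is therefore of the form $1+t\big(Z_0+(Z'-Z)/t\big)$ with such $Z,Z'$ and a non-zero integer $t$, and it belongs to $\OO$. The rate of this branching tends to $m(v)$ as $q\to\infty$.\qed

The second tool is a version of the estimates for generic products in \cite{Be}. We will use infinitely many branchings at once, so the quality of general position cannot be uniform. It is enough that at each junction it is controlled by the smaller of the two adjacent indices.

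\begin{lem}\label{product}
Let $Y_0\subseteq Y_1\subseteq\cdots$ be compact subsets of $\OO$. There exist closed balls $V_0\supseteq V_1\supseteq\cdots$ about $0$ in $\nL^-$, of radii $0<r_j\le2^{-j}$, and positive constants $R_j$, $C_j$, such that
\begin{equation}\label{robust}
\exp(V_j)\,Y_j\exp(V_j)\subset\OO
\end{equation}
and the following holds. Let $j_1,\dots,j_{n+1}\ge0$ and
$$g=\exp(u_1)w_1y_1\cdots\exp(u_n)w_ny_n\,,$$
where $u_i\in\aL^+$, $\amin(u_i)\ge R_{j_i}$, $w_i\in\{w_0,w_0^{-1}\}$ and $y_i\in Y_{\min(j_i,j_{i+1})}$. Then
\begin{enumerate}
\item[{\rm (a)}] there is a $2^{-n}$-Lipschitz map $F:V_{j_{n+1}}\to V_{j_1}$ with $g\exp(\zeta)P=\exp(F(\zeta))P$;
\item[{\rm (b)}] $\|\kappa(g)-\sum_{i=1}^n u_i\|\le\sum_{i=1}^nC_{j_i}$.
\end{enumerate}
\end{lem}
\prf Since $\OO$ is open we can choose the balls inductively so that (\ref{robust}) holds. For $w=w_0^{\pm1}$, $y\in Y_i$ and $\zeta\in V_i$ the element $wy\exp\zeta$ lies in $N^-MAN$. We write
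$$wy\exp\zeta\in\exp(f)\,M\exp(z)\,N\,,\qquad f\in\nL^-,\ z\in\aL\,,$$
where $f$ and $z$ depend smoothly on $y$ and $\zeta$. Let $B_j$ bound $\|f\|$, $\|z\|$, $\|\kappa(y)\|$ and the derivative of $f$ in $\zeta$ on the compact set $\bigcup_{i\le j}Y_i\times V_i$. We choose $R_j>0$ with $e^{-R_j}B_j\le\min(r_j,1/2)$.

Consider the $i$-th factor of $g$ and a point $\zeta\in V_{j_{i+1}}$. With $j:=\min(j_i,j_{i+1})\le j_i$ we have $(y_i,\zeta)\in Y_j\times V_j$. Hence
$$\exp(u_i)w_iy_i\exp\zeta\in\exp(F_i(\zeta))\,M\exp(u_i+z_i)\,N\,,\qquad\|z_i\|\le B_{j_i}\,,$$
where $F_i:=\Ad(\exp u_i)\circ f$. By (\ref{contract}) the map $F_i$ sends $V_{j_{i+1}}$ into $V_{j_i}$ and is $\frac12$-Lipschitz. Composing these maps gives (a).

Starting with $\zeta=0$ we also get $g\in N^-M\exp\big(\sum(u_i+z_i)\big)N$. So (\ref{lowerk}) and (\ref{subadd}) yield
$$\sum_i\chi_\alpha(z_i)\ \le\ \chi_\alpha\Big(\kappa(g)-\sum_iu_i\Big)\ \le\ \sum_i\chi_\alpha(\kappa(y_i))$$
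for all $\alpha\in\Pi$. As the $\chi_\alpha$ form a basis of $\aL^*$, (b) holds with $C_j$ a fixed multiple of $B_j$.\qed

\section{Groups with prescribed growth indicator}\label{Construction}

In this section we prove the following result. In view of Proposition~\ref{rates} it contains Theorem B.

\begin{thr}\label{realize}
Let $\psi$ be admissible, with $\psi\le b/2$ on the interior of $\LL_\psi$. Then there is a Zariski dense, free, transverse subgroup $\Gamma\subset G$ with $\psi_\Gamma=\psi$. It is an increasing union of Zariski dense Borel Anosov groups whose growth indicators converge to $\psi$ on the interior of $\LL_\psi$.
\end{thr}

We begin by reserving room for the generators. Let $Z_{-1}\subset G$ be a compact set with non-empty interior. Since $\OO$ is open and dense, we can choose inductively for $i\ge0$ compact sets $X_i,Z_i\subset Z_{i-1}$ with non-empty interior such that
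$$X_i^{-1}Z_i\subset\OO$$
and the diameter of $Z_i$ tends to zero. Then $X_{i'}\subset Z_i$ for $i'>i$, and the $Z_i$ intersect in a single point $z_\infty$.

Next we fix a countable dense set of unit vectors in the interior of $\LL_\psi$, and a sequence $(v_j)_{j\ge1}$ which runs through each of them infinitely often. We put
$$h_j:=\frac{j}{j+1}\,\psi(v_j)>0\,.$$
As $2h_j<b(v_j)$, there is a branching $(L_j,D_j)$ of slope $v_j$ with
\begin{equation}\label{half}
\#D_j\ge e^{2h_jL_j}\,.
\end{equation}
We may assume that $E(D_j)$ is so close to the identity that there are a non-empty open set $O_j\subset G$ and an element $x_j'\in G$ with
$$O_j\,E(D_j)\subset X_{2j-1}\,,\qquad x_j'\,\sigma(E(D_j))\subset X_{2j}\,.$$
For $j\ge0$ let $Y_j\subset\OO$ be the union of the sets $(X_i^{-1}Z_i)^{\pm1}$, $0\le i\le2j$, and of the sets $Y(D_i)$ and $\sigma(Y(D_i))$, $1\le i\le j$. Lemma~\ref{product} provides $V_j$, $R_j$ and $C_j$. We increase each $C_j$ by twice the maximum of $\|\kappa\|$ on $Z_{-1}$.

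For an integer $k_j\ge j$ we define $T_j$ by
\begin{equation}\label{defT}
h_jT_j=k_j\log\#D_j+\sqrt{k_j}\,.
\end{equation}
By (\ref{half}) the number $\Delta_j:=T_j-2k_jL_j$ is at least $\sqrt{k_j}/h_j$. Since $\psi$ is continuous at $v_j$, we can take $k_j$ so large that
\begin{equation}\label{kbig}
k_je^{-\sqrt{k_j}}\le2^{-j-2}\,,\qquad T_j\ge jC_j\,,\qquad\Delta_j\,\amin(v_j)\ge R_j\,,
\end{equation}
and such that for all $\tau\ge\Delta_j$ and all $e\in\aL$ with $\|e\|\le C_j$
\begin{equation}\label{absorb}
\psi(\tau v_j+e)\ge h_j\tau\,,\qquad\amin(\tau v_j+e)\ge j\,.
\end{equation}
By $\iota$-invariance the same inequalities hold for $\iota v_j$.

The {\sf generators of level $j$} are the elements
$$s_{j,p}:=x_jn_p\,\exp(T_jv_j)\,w_0\,\big(x_j'\sigma(n_p)\big)^{-1}\,,\qquad p\in D_j^{k_j}\,,$$
where $x_j\in O_j$ is still to be chosen. Let $\Gamma_j$ be the group generated by the levels $1,\dots,j$, with $\Gamma_0=\{1\}$, let $H_j$ be its Zariski closure in $G$, and put $\Gamma:=\bigcup_j\Gamma_j$.

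We use the $x_j$ to obtain Zariski density. If $H_{j-1}\ne G$, then for each $q\ge1$ the set $\{g\in G:g^q\in H_{j-1}\}$ is a proper analytic subset of $G$. By Baire's theorem we can therefore choose $x_j$ so that, for one word $p$, no positive power of $s_{j,p}$ lies in $H_{j-1}$. Then $H_{j-1}$ has infinite index in $H_j$, so $\dim H_j>\dim H_{j-1}$. Hence $\Gamma_j$ is Zariski dense for $j\ge\dim G$.

The formal symbols $s_{j,p}^{\pm1}$ will be called {\sf letters}. A {\sf class} consists of all letters with given level and given exponent. We write $j(s)$ for the level of a letter $s$, and $T_s$, $L_s$, $h_s$ for the constants of this level. Further we put
$$(x_s,v_s,w_s):=\left\{\begin{array}{ll}(x_jn_p,\ v_j,\ w_0)&\mbox{if }s=s_{j,p}\,,\\[1mm](x_j'\sigma(n_p),\ \iota v_j,\ w_0^{-1})&\mbox{if }s=s_{j,p}^{-1}\,.\end{array}\right.$$
Then every letter satisfies
\begin{equation}\label{letter}
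s=x_s\exp(T_sv_s)\,w_s\,x_{s^{-1}}^{-1}\,,\qquad v_{s^{-1}}=\iota v_s\,.
\end{equation}
For distinct letters $s,s'$ of the same class let $c(s,s')<k_{j(s)}$ be the length of the longest common prefix of their words. For letters of different classes we set $c(s,s')=0$. In either case, with $c=c(s,s')$,
\begin{equation}\label{overlap}
x_s^{-1}x_{s'}=\exp(cL_sv_s)\,y\,\exp(-cL_{s'}v_{s'})\qquad\mbox{for some }y\in Y_{\min(j(s),j(s'))}\,.
\end{equation}
Within one class this is (\ref{turn}) or its image under $\sigma$. For different classes it holds because $x_s$ and $x_{s'}$ lie in different sets $X_i$.

Now let $\gamma=s_1\cdots s_n$ be a non-empty reduced word and $z\in X_0$. We put $j_i:=j(s_i)$, $j_{n+1}:=0$, $c_i:=c(s_i^{-1},s_{i+1})$ for $1\le i<n$, $c_0=c_n:=0$, and
$$\tau_i:=T_{s_i}-(c_{i-1}+c_i)L_{s_i}\ \ge\ \Delta_{j_i}\,.$$
We have $w_s\exp(tv_{s^{-1}})=\exp(-tv_s)w_s$ for all $t\in\RR$. So (\ref{letter}) and (\ref{overlap}) give
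\begin{equation}\label{normalform}
\gamma z=x_{s_1}\cdot\exp(\tau_1v_{s_1})w_{s_1}y_1\cdots\exp(\tau_nv_{s_n})w_{s_n}y_n\,,\qquad y_i\in Y_{\min(j_i,j_{i+1})}\,,
\end{equation}
where $y_n=x_{s_n^{-1}}^{-1}z$. For $i<n$ the $i$-th factor only depends on $s_1,\dots,s_{i+1}$. By (\ref{kbig}) the hypotheses of Lemma~\ref{product} are satisfied.

\begin{lem}\label{cartan}
For every non-empty reduced word $\gamma=s_1\cdots s_n$ we have
$$\Big\|\kappa(\gamma)-\sum_i\tau_iv_{s_i}\Big\|\le\sum_iC_{j_i}\,,\qquad\psi(\kappa(\gamma))\ge\sum_ih_{s_i}\tau_i\,,\qquad\amin(\kappa(\gamma))\ge\sum_ij_i\,.$$
In particular $\Gamma$ is free on the $s_{j,p}$, regular and discrete, and each $\Gamma_j$ is Borel Anosov.
\end{lem}
\prf The first estimate follows from (\ref{normalform}), Lemma~\ref{product} (b) and (\ref{lipschitz}). It allows us to write $\kappa(\gamma)=\sum_i(\tau_iv_{s_i}+e_i)$ with $\|e_i\|\le C_{j_i}$. The other two estimates then follow from (\ref{absorb}), because $\psi$ and $\amin$ are superadditive. Finally $\sum j_i\ge n$, and only finitely many reduced words have $\sum j_i$ below a given bound.\qed

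The next proposition is the place where the factor $1/2$ is needed. A common prefix is cancelled from two letters, but it restricts the choice of only one of them.

\begin{prp}\label{upper}
The series $\sum_{\gamma\in\Gamma}e^{-\psi(\kappa(\gamma))}$ converges. Hence $\psi_\Gamma\le\psi$.
\end{prp}
\prf If $c_i\ne0$, then $s_i$ and $s_{i+1}$ have the same level. So Lemma~\ref{cartan}, (\ref{half}) and (\ref{defT}) give
$$e^{-\psi(\kappa(\gamma))}\ \le\ \prod_{i=1}^ne^{-h_{s_i}T_{s_i}+2h_{s_i}L_{s_i}c_{i-1}}\ \le\ \prod_{i=1}^n(\#D_{j_i})^{c_{i-1}-k_{j_i}}\,e^{-\sqrt{k_{j_i}}}\,.$$
We fix $s_1,\dots,s_{i-1}$ and sum the $i$-th factor over all possible letters $s_i$ in one class of level $j$. For each value $c\in\{0,\dots,k_j-1\}$ of $c_{i-1}$ there are at most $(\#D_j)^{k_j-c}$ such letters. So this sum is at most $k_je^{-\sqrt{k_j}}\le2^{-j-2}$. There are two classes of each level, hence the sum over all possible $s_i$ is at most $1/2$. The reduced words of length $n$ therefore contribute at most $2^{-n}$ to the series. The last assertion follows from Proposition~\ref{criterion} (a).\qed

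\begin{prp}\label{lower}
On the interior of $\LL_\psi$ the functions $\psi_{\Gamma_j}$ increase to $\psi$. Moreover $\psi_\Gamma=\psi$ on $\aL^+$.
\end{prp}
\prf Consider the $(\#D_j)^{k_jn}$ positive words of length $n$ in the generators of level $j$. For these words all $c_i$ vanish, so $\|\kappa(\gamma)-nT_jv_j\|\le nC_j$ by Lemma~\ref{cartan}. Their Cartan projections lie in the closed cone $\Cc_j\subset\aL^+$ spanned by the ball of radius $C_j$ about $T_jv_j$. With
$$\theta_j:=\frac{k_j\log\#D_j}{T_j+C_j}=\frac{h_jT_j-\sqrt{k_j}}{T_j+C_j}$$
they contribute at least $1$ to the series $\sum e^{-\theta_j\|\kappa(\gamma)\|}$ for every $n$. By Proposition~\ref{criterion} (b) there is a unit vector $u_j\in\Cc_j$ with $\psi_{\Gamma_j}(u_j)\ge\theta_j$.

Let $v$ belong to our countable dense set, and let $j\to\infty$ through the indices with $v_j=v$. Then $C_j/T_j\to0$ by (\ref{kbig}) and $\sqrt{k_j}/T_j\to0$ by (\ref{defT}). Hence $u_j\to v$ and $\theta_j\to\psi(v)$.

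The function $\psi_\infty:=\sup_j\psi_{\Gamma_j}$ is homogeneous, it is concave by Theorem~\ref{quint}, and $\psi_\infty\le\psi_\Gamma\le\psi$. The convex set on which it is finite contains the rays through the $u_j$, so it is dense in $\LL_\psi$ and contains the interior of $\LL_\psi$. Therefore $\psi_\infty$ is continuous on this interior. We obtain $\psi_\infty(v)\ge\psi(v)$ for all $v$ in our dense set, and hence $\psi_\infty=\psi_\Gamma=\psi$ on the interior of $\LL_\psi$.

Finally let $v\in\LL_\psi$ be arbitrary and $v'$ an interior point. Since $\psi_\Gamma$ is upper semicontinuous and $\psi$ is superadditive,
$$\psi_\Gamma(v)\ge\limsup_{\eps\searrow0}\psi_\Gamma(v+\eps v')=\limsup_{\eps\searrow0}\psi(v+\eps v')\ge\psi(v)\,.$$
Outside $\LL_\psi$ both functions equal $-\infty$ by Proposition~\ref{upper}.\qed

The following proposition completes the proof of Theorem~\ref{realize}.

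\begin{prp}
Any two points $\xi,\xi'$ of the limit set of $\Gamma$ are equal or opposite.
\end{prp}
\prf The set $X_0$ has non-empty interior. So by (\ref{dynamics}) there are $z\in X_0$ and two sequences $(\gamma_n)$, $(\gamma_n')$ of distinct elements of $\Gamma$ with $\gamma_nzP\to\xi$ and $\gamma_n'zP\to\xi'$.

Each level contains finitely many letters. After passing to a subsequence, the first letter of $\gamma_n$ is either constant or its level tends to infinity. In the first case we repeat the argument with the second letter, and so on. By a diagonal argument the sequence acquires an {\sf address}, which is either an infinite reduced word or a finite reduced word followed by the symbol $\infty$. We do the same for $(\gamma_n')$.

Suppose that both addresses are the same infinite word $s_1s_2\cdots$, and fix $q\ge1$. For large $n$ the first $q$ factors in (\ref{normalform}) agree for $\gamma_n$ and $\gamma_n'$. We apply Lemma~\ref{product} (a) first to the remaining factors and then to these $q$ factors. This shows that $\gamma_nzP=x_{s_1}\exp(\zeta)P$ and $\gamma_n'zP=x_{s_1}\exp(\zeta')P$ with $\zeta,\zeta'\in V_0$ and $\|\zeta-\zeta'\|\le2^{1-q}$. As $q$ is arbitrary, $\xi=\xi'$.

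In all other cases we translate by the inverse of the longest common initial word of the addresses. So we may assume that their first entries are different or both equal to $\infty$. If the address of $(\gamma_n)$ begins with a letter $s$, then
\begin{equation}\label{location}
\xi\in x_s\exp(cL_sv_s)\exp(V_{j(s)})P\qquad\mbox{for every }\ 0\le c\le k_{j(s)}\,.
\end{equation}
Indeed, Lemma~\ref{product} (a) still applies to (\ref{normalform}) when $\tau_1$ is replaced by $\tau_1-cL_s\ge\Delta_{j(s)}$, and the set in (\ref{location}) is compact. If the address begins with $\infty$, the same argument with $c=0$ gives $\xi=z_\infty P$, because $x_s\to z_\infty$ and $r_{j(s)}\to0$ as $j(s)\to\infty$.

If both first entries are $\infty$, then $\xi=\xi'$. If they are a letter $s$ and $\infty$, then $x_s^{-1}z_\infty\in Y_{j(s)}$, and the flags are opposite by (\ref{robust}) and (\ref{location}) with $c=0$. If they are distinct letters $s$ and $s'$, we use (\ref{location}) for both flags with $c=c(s,s')$. They are then opposite by (\ref{overlap}) and (\ref{robust}).\qed

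\section{Consequences}\label{Consequences}

It remains to combine the results of the previous sections.

\medskip
\noindent{\sl Proof of Theorem D.}\ If $\psi\le Cm$, then Theorem B applies to $(c/C)\psi$ and produces a Zariski dense subgroup which is transverse, hence regular and discrete. In each of the three cases the converse is Theorem C.\qed

\noindent{\sl Proof of Theorem A.}\ As $G$ has no compact factors, its Lie algebra is simple if and only if $W$ is irreducible. So by Proposition~\ref{types}, condition (ii) means that $m>0$ on $\aL^+\setminus\{0\}$.

If this holds, then $m$ is bounded below by a positive multiple of the norm. Every admissible function $\psi$ then satisfies $t\psi\le cm$ for all small $t>0$, and Theorem B applies.

If it fails, then the rank $r$ is at least two, and $m(\varpi_\alpha)=0$ for some $\alpha\in\Pi$ by (\ref{mpositive}). The geometric mean
$$\psi:=\Big(\prod_{\beta\in\Pi}\beta\Big)^{1/r}$$
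is admissible and vanishes on $\partial\aL^+$. At the point $v_\eps:=\varpi_\alpha+\eps\sum_{\beta\in\Pi}\varpi_\beta$ we have $\psi(v_\eps)\ge\eps^{(r-1)/r}$, whereas $m(v_\eps)=O(\eps)$ because $m$ is Lipschitz. By Theorem C no positive multiple of $\psi$ is the growth indicator of a discrete subgroup.\qed

\noindent{\sl Proof of Theorem E.}\ Let $v_0$ be an $\iota$-invariant interior point of $\aL^+$, and $B$ a closed ball about $v_0$ in the hyperplane $v_0+v_0^\perp$ which lies in the interior of $\aL^+$. Consider an $\iota$-invariant compact convex set $B'\subseteq B$ with non-empty relative interior, and a positive, concave, upper semicontinuous, $\iota$-invariant function on $B'$. Extended homogeneously to the cone over $B'$, and by $-\infty$ elsewhere, this function is admissible. It is bounded by a multiple of $m$, since $m\ge\amin>0$ on $B$. So by Theorem D it suffices to give three such functions.

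A constant function on $B$ has a linear extension. If $(u_i)$ is dense in the relative interior of $B$ and $C$ is large, then
$$u\mapsto C-\sum_{i\ge1}2^{-i}\big(\|u-u_i\|+\|u-\iota u_i\|\big)$$
is a sum of concave functions and is not differentiable at any $u_i$.

Finally let the rank be at least three. Since $\iota$ is an involution which permutes $\Pi$, its fixed space has dimension at least two. So there is an orthogonal decomposition $v_0^\perp=\RR e\oplus E$ with $\iota e=e\ne0$ and $E\ne0$. For small $\eps>0$ let $B'$ be the set of points $v_0+\eps(te+u)$ with $u\in E$ and $\|u\|^2\le t\le1$. We take the function $2-\|u\|^2/t$, with value $2$ at $t=0$. It is concave and upper semicontinuous, and it equals $1$ on the paraboloid $\|u\|^2=t>0$. Hence it is discontinuous at $v_0$.\qed

We end with two examples which show the difference between simple groups and products.

\medskip
\noindent{\sc Example 1}\quad For $G=\SL_3(\RR)$ we have $m=\rho$, so every admissible function $\psi\le\rho/2$ is a growth indicator. In particular there is a Zariski dense free transverse group with $\psi_\Gamma=\rho/2$ on the whole closed chamber. It grows exponentially along the walls although it is regular. If $G$ is simple with Weyl group of type $B_2$, $G_2$ or $F_4$, then $\iota$ is the identity, and Theorem A realizes a multiple of the linear form $\langle\varpi_\alpha,\cdot\,\rangle$. For the resulting group the direction of maximal growth is $\varpi_\alpha$, which is singular.

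\medskip
\noindent{\sc Example 2}\quad For $G=\SL_2(\RR)\times\SL_2(\RR)$, with simple roots $\alpha_1$ and $\alpha_2$, we have $m=\min(\alpha_1,\alpha_2)$. The second construction in the proof of Proposition~\ref{rates}, carried out diagonally in both factors, gives $b\ge m$. So every admissible function $\psi\le\frac12\min(\alpha_1,\alpha_2)$ is a growth indicator. By Theorem~\ref{linearbound}, a growth indicator which is non-positive on the walls is at most $\min(\alpha_1,\alpha_2)$. Thus the two bounds differ by a factor of two, and no positive multiple of $\sqrt{\alpha_1\alpha_2}$ occurs.

\end{document}
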